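\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\forces}{\Vdash}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\lin}{lin}

\begin{document}

\title[Overcomplete sets of cardinality $\omega_2$]{On overcomplete sets of cardinality $\omega_2$ and compact spaces with a small diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An overcomplete set in a Banach space $X$ is a set of cardinality $\dens(X)$ all of whose subsets of that cardinality are linearly dense in $X$. In the examples known so far $\dens(X)\leq\omega_1$, and P. Koszmider asked whether this bound is a theorem of {\sf ZFC}. We show that it is undecidable.

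Consistently, an isometric predual of $\ell_1(\omega_2)$ admits an overcomplete set. This space is not a union of $\omega_1$ hyperplanes, which answers a question of G\l odkowski and Koszmider. Its dual ball is a nonmetrizable compact space with a small diagonal, so the metrization problem of Hu\v sek is undecidable as well.

In the opposite direction we prove in {\sf ZFC} that an overcomplete set of cardinality $\kappa$ can exist only if $\kappa\leq\cc$, or $\cf(\kappa)=\omega_1$ and $\kappa<2^{\omega_1}$. Hence $\kappa\leq\omega_1$ under {\sf GCH} and under {\sf PFA}.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper Banach spaces are real and infinite dimensional, and compact spaces are Hausdorff. The remaining conventions are collected in Section \ref{terminology}. We study the following notion of Russo and Somaglia.

\begin{definition}[\cite{russo}]
A subset $Y$ of a Banach space $X$ is overcomplete if it has cardinality $\dens(X)$ and each of its subsets of cardinality $\dens(X)$ spans a dense subspace of $X$.
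\end{definition}

Overcomplete sets are known to exist in:
\begin{itemize}
\item separable spaces (\cite{klee});
\item ({\sf CH}) spaces whose duals have density $\omega_1$ (\cite{russo});
\item WLD spaces of density $\omega_1$, $C([0,\omega_1])$ and some related spaces (\cite{over}).
\end{itemize}
All these spaces have density at most $\omega_1$. Above $\omega_1$ only negative results have been available. A space $X$ with $\dens(X)>\omega_1$ has no overcomplete set in any of the following cases:
\begin{itemize}
\item $\cf(\dens(X))>\cc$, or $X$ has a fundamental biorthogonal system (\cite{russo});
\item $\cf(\dens(X))>\omega_1$ and $X$ contains $\ell_1(\omega_1)$, or is a nonreflexive Grothendieck space, or is $C(K)$ with $K$ scattered (\cite{over});
\item ({\sf PFA}) $\cf(\dens(X))>\omega_1$ (\cite{hyperplanes}).
\end{itemize}
Accordingly, the first question in Section 7 of Koszmider's paper \cite{over} is whether {\sf ZFC} proves that only spaces of density at most $\omega_1$ can have overcomplete sets. Our main result is a negative answer:
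\begin{itemize}
\item It is consistent that there is a Banach space $X$ of density $\omega_2$, with $X^*$ isometric to $\ell_1(\omega_2)$, which admits an overcomplete set (Theorem \ref{main-positive}). The continuum may be $\omega_2$ or arbitrarily large (Corollary \ref{any-c}).
\end{itemize}
We complement it with the following {\sf ZFC} results, which cover also the singular densities:
\begin{itemize}
\item Let $X$ admit an overcomplete set. If $\cf(\dens(X))\neq\omega_1$, then $\dens(X)\leq\cc$. If $\cf(\dens(X))=\omega_1$, then $\dens(X)<2^{\omega_1}$ (Theorem \ref{main-negative}).
\item If $K$ is a scattered compact space and $|K|>\omega_1$, then $C(K)$ has no overcomplete set (Theorem \ref{scattered}). This settles another question from Section 7 of \cite{over}.
\end{itemize}
By Corollary \ref{any-c} the bound $\cc$ can be attained when {\sf CH} fails.

The problem has a topological side, which was discovered by G\l odkowski and Koszmider in \cite{hyperplanes}. A space with an overcomplete set of cardinality $\omega_2$ cannot be covered by $\omega_1$ hyperplanes, and they showed that the dual ball of a space which cannot be so covered has a small diagonal. Whether compact spaces with a small diagonal are metrizable is a problem going back to Hu\v sek \cite{husek}. The answer is positive under {\sf CH} (Juh\'asz and Szentmikl\'ossy \cite{js}), under {\sf PFA} (Dow and Pavlov \cite{dow-pavlov}) and in many c.c.c. extensions (Dow and Hart \cite{dow-hart}). To our knowledge no consistent counterexample has been found before. The closest earlier result seems to be the compact space of Juh\'asz, Koszmider and Soukup \cite{jks}, which is not first countable and has no nontrivial convergent $\omega_1$-sequences. We conclude that each of the following statements is independent of {\sf ZFC} (Theorem \ref{independence}):
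\begin{itemize}
\item Every Banach space with an overcomplete set has density at most $\omega_1$.
\item Every nonseparable Banach space is a union of $\omega_1$ hyperplanes (Question 5 (1) of \cite{hyperplanes}).
\item Every compact space with a small diagonal is metrizable.
\end{itemize}
It also follows that, consistently, the class of spaces with overcomplete sets is not closed under direct sums (Corollary \ref{sums}).

Let us describe the methods and the layout of the paper. Our space is spanned in $\ell_\infty(\omega_2)$ by the columns of a generic triangular $\omega_2\times\omega_2$ matrix. A forcing condition locates finitely many entries up to a small error, and promises that on its columns all the other rows will be small combinations of its own rows. Since no entry above the diagonal is ever decided exactly, we can take many similar conditions and move one column in each of them, alternately by $\delta$ and by $-\delta$ times a prescribed column. After amalgamation, an alternating sum of the moved columns approximates the prescribed one (Lemma \ref{approximation}). This is the source of overcompleteness.

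To preserve cardinals we use a function with the property $\Delta$, introduced by Baumgartner and Shelah \cite{bs}. The amalgamation of Section \ref{amalgamations} is a linear analogue of the one used for scattered spaces by Rabus \cite{rabus} and by Juh\'asz and Soukup \cite{juhasz-soukup}; see also \cite{brech}, where this method yields a space $C(K)$ of density $\omega_2$ without uncountable biorthogonal systems. The ideas of forcing preduals of $\ell_1(\omega_1)$ with finite dimensional conditions, and of obtaining approximations by averaging over many amalgamated conditions, appear in the work of Lopez-Abad and Todorcevic \cite{generic}.

Section 2 recalls the results we quote and contains two lemmas on chains of subspaces. Section \ref{amalgamations} is finite dimensional. Forcing appears only in Section \ref{consistency}. Section \ref{negative} contains the {\sf ZFC} results; there we follow \cite{hyperplanes} in applying a theorem of \cite{js} to dual balls. The independence results are deduced in Section \ref{independence-section}, and the last section lists what we were not able to decide.

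\section{Preliminaries}

\subsection{Notation and terminology}\label{terminology}

An ordinal is the set of the smaller ordinals, so $F\cap\beta=\{\alpha\in F:\alpha<\beta\}$. We write $\cc$ for $2^\omega$, and $[A]^2$ and $[A]^{\leq\omega}$ for the families of the two-element and of the countable subsets of $A$. A family of sets is a $\Delta$-system with root $R$ if any two members with different indices intersect in $R$. For forcing, $\square_{\omega_1}$, {\sf PFA} and infinite combinatorics we refer to \cite{jech, kunen}. Stronger conditions are smaller.

The density of a Banach space $X$ is denoted by $\dens(X)$ and the linear span of $Y\subseteq X$ by $\lin(Y)$. The dual ball $B_{X^*}$ always carries the weak$^*$ topology. A hyperplane is the kernel of a nonzero element of $X^*$.

A compact space $K$ has a \emph{small diagonal} if each uncountable subset of $K^2$ disjoint from the diagonal has an uncountable subset whose closure is still disjoint from the diagonal. It has \emph{tightness at most $\lambda$} if for every $A\subseteq K$ the closure of $A$ is the union of the closures of the subsets of $A$ of cardinality at most $\lambda$. A \emph{convergent $\mu$-sequence} is an injective sequence $(t_\xi)_{\xi<\mu}$ for which there is a point each of whose neighbourhoods contains a final segment of the sequence.

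\subsection{Some previous results}

\begin{theorem}\label{known}
Let $X$ be a Banach space which admits an overcomplete set.
\begin{enumerate}
\item {\rm(\cite{russo})} $\cf(\dens(X))\leq\cc$.
\item {\rm(\cite[Theorem 8]{hyperplanes})} If {\sf PFA} holds, then $\cf(\dens(X))\leq\omega_1$.
\end{enumerate}
\end{theorem}

By a theorem of Arhangel'ski\u\i\ (see \cite{juhasz}), a compact space of tightness bigger than $\lambda$ contains a free sequence of length $\lambda^+$. Juh\'asz and Szentmikl\'ossy proved that a compact space with a free sequence of uncountable regular length has a convergent one of the same length. So we have:

\begin{theorem}[\cite{js}]\label{tightness}
Let $\lambda$ be an infinite cardinal. A compact space with no convergent $\lambda^+$-sequence has tightness at most $\lambda$.
\end{theorem}

\begin{definition}[\cite{bs}]\label{def-delta}
Let $f:[\omega_2]^2\rightarrow[\omega_2]^{\leq\omega}$ satisfy $f(\{\xi,\eta\})\subseteq\min\{\xi,\eta\}$ for all distinct $\xi,\eta<\omega_2$. We say that finite sets $D,D'\subseteq\omega_2$ are in $\Delta$-position if for all $\tau\in D\cap D'$, $\xi\in D\setminus D'$ and $\eta\in D'\setminus D$ the following hold:
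\begin{enumerate}[(a)]
\item if $\tau<\xi$ and $\tau<\eta$, then $\tau\in f(\{\xi,\eta\})$;
\item if $\tau<\eta$, then $f(\{\tau,\xi\})\subseteq f(\{\xi,\eta\})$;
\item if $\tau<\xi$, then $f(\{\tau,\eta\})\subseteq f(\{\xi,\eta\})$.
\end{enumerate}
The function $f$ has the property $\Delta$ if every uncountable family of finite subsets of $\omega_2$ has two distinct members in $\Delta$-position.
\end{definition}

Note that being in $\Delta$-position is a symmetric relation.

\begin{theorem}\label{delta-exists}
The existence of a function with the property $\Delta$ is consistent with {\sf ZFC} {\rm(\cite{bs})}. In fact it follows from $\square_{\omega_1}$ {\rm(}Todorcevic, see \cite{walks}{\rm)}.
\end{theorem}

\subsection{General facts}

Let $\mu$ be an uncountable regular cardinal. A \emph{$\mu$-chain} in a Banach space $X$ is a nondecreasing sequence $(X_\xi)_{\xi<\mu}$ of proper closed subspaces whose union is $X$. The next two lemmas are variants of arguments from \cite{russo, over, hyperplanes}.

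\begin{lemma}\label{chain}
Suppose that $X$ has a $\mu$-chain and an overcomplete set, and that $\dens(X)>\mu$. Then $\cf(\dens(X))=\mu$.
\end{lemma}
\begin{proof}
Let $Y$ be overcomplete, $\kappa=|Y|$ and $\kappa_\xi=|Y\cap X_\xi|$. The cardinals $\kappa_\xi$ are smaller than $\kappa$ and form a nondecreasing sequence. Since $\kappa\leq\mu\cdot\sup_{\xi<\mu}\kappa_\xi$ and $\mu<\kappa$, this sequence is cofinal in $\kappa$. Its length $\mu$ is regular, so $\cf(\kappa)=\mu$.
\end{proof}

\begin{lemma}\label{sequence}
If $B_{X^*}$ contains a convergent $\mu$-sequence, then $X$ has a $\mu$-chain.
\end{lemma}
\begin{proof}
Let $(x_\xi^*)_{\xi<\mu}$ converge to $x^*$. We may assume that all terms differ from $x^*$. As $\cf(\mu)>\omega$, for each $x\in X$ the reals $x_\xi^*(x)$ are eventually equal to $x^*(x)$. So the subspaces $X_\xi=\bigcap_{\xi\leq\eta<\mu}\ker(x_\eta^*-x^*)$ form a $\mu$-chain.
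\end{proof}

\section{Amalgamations of triangular matrices}\label{amalgamations}

In this section and the next one $f$ is a fixed function with the property $\Delta$.

Let $D\subseteq\omega_2$ be finite. By $\M(D)$ we denote the set of all $a:D\times D\rightarrow\R$ such that $a(\alpha,\alpha)=1$ for all $\alpha\in D$ and $a(\alpha,\gamma)=0$ whenever $\alpha>\gamma$. We identify $\M(D)$ with $\R^{[D]^2}$, equipped with the maximum metric. For $F\subseteq D$ we write $a|F$ for the restriction of $a$ to $F\times F$, and we consider $\ell_1(F)$ as a subspace of $\ell_1(D)$. The unit vectors of $\ell_1(D)$ are denoted by $e_\alpha$. For $u\in\ell_1(D)$ the function $ua:D\rightarrow\R$ is the corresponding combination of the rows of $a$:
$$(ua)(\gamma)=\sum_{\alpha\in D}u(\alpha)a(\alpha,\gamma).$$
The matrix $a|F$ is invertible. So for each $u\in\ell_1(D)$ there is a unique $P_F^au\in\ell_1(F)$ such that
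$$(P^a_Fu)a=ua\quad\hbox{on }F.$$
This defines a linear projection $P_F^a$ of $\ell_1(D)$ onto $\ell_1(F)$, which depends continuously on $a$, and $P_F^au=0$ if and only if $ua$ vanishes on $F$. If $G\subseteq F$, then $P^a_GP^a_F=P^a_G$, and $P_G^a$ agrees with $P_G^{a|F}$ on $\ell_1(F)$. For this reason we usually omit the superscript.

\begin{definition}
Let $D\subseteq\omega_2$ be finite, $F\subseteq D$ and $a\in\M(D)$.
\begin{enumerate}
\item $F$ is norming for $a$ if $\|P_Fe_\alpha\|_1<1/2$ for every $\alpha\in D\setminus F$.
\item $F$ is closed in $D$ if $f(\{\alpha,\beta\})\cap D\subseteq F$ for all distinct $\alpha,\beta\in F$.
\item $a$ is admissible if every set closed in $D$ is norming for $a$.
\end{enumerate}
\end{definition}

Clearly, if $F$ is closed in $D$ and $D'\subseteq D$, then $F\cap D'$ is closed in $D'$.

\begin{lemma}\label{basic}
Let $a\in\M(D)$, $G\subseteq F\subseteq D$, $u\in\ell_1(D)$ and $\beta<\omega_2$.
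\begin{enumerate}
\item If $ua$ vanishes on $F\cap\beta$, then $P_Fu\in\ell_1(F\setminus\beta)$.
\item If $F$ is norming for $a$ and $G$ is norming for $a|F$, then $G$ is norming for $a$.
\item The matrices for which $F$ is norming form an open subset of $\M(D)$, and so do the admissible matrices.
\item The entries of an admissible matrix belong to $[-1,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $v=P_Fu\neq0$ and let $\gamma\in F$ be the least element of its support. Then $(ua)(\gamma)=(va)(\gamma)=v(\gamma)\neq0$, so $\gamma\geq\beta$.

(2) For $\alpha\in F\setminus G$ the inequality $\|P_Ge_\alpha\|_1<1/2$ is assumed, and it follows that $P_G$ has norm at most one on $\ell_1(F)$. So for $\alpha\in D\setminus F$ we have $\|P_Ge_\alpha\|_1=\|P_GP_Fe_\alpha\|_1\leq\|P_Fe_\alpha\|_1<1/2$.

(3) Both sets are defined by finitely many strict inequalities between continuous functions.

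(4) Singletons are closed and $P_{\{\gamma\}}e_\alpha=a(\alpha,\gamma)e_\gamma$.
\end{proof}

\begin{definition}\label{def-amalgam}
Let $m\geq2$ and let $D_1,\dots,D_m$ be a $\Delta$-system of finite subsets of $\omega_2$ with root $R$ and union $D$. Suppose that the matrices $a_i\in\M(D_i)$ have the same restriction to $R$. Their amalgam is the function $a:D\times D\rightarrow\R$ which extends each $a_i$ and satisfies
$$a(\alpha,\gamma)=\sum_{\tau\in R}(P^{a_i}_Re_\alpha)(\tau)\,a_j(\tau,\gamma)$$
whenever $\alpha\in D_i\setminus R$, $\gamma\in D_j\setminus R$ and $i\neq j$.
\end{definition}

\begin{lemma}\label{vanishing}
In the situation of Definition \ref{def-amalgam} we have $a\in\M(D)$. Moreover, if $i\neq j$, $u\in\ell_1(D_i)$ and $\beta<\omega_2$, then
\begin{enumerate}
\item $ua=(P_Ru)a$ on $D_j$;
\item if $ua$ vanishes on $R\cap\beta$, then it vanishes on $D_j\cap\beta$.
\end{enumerate}
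\end{lemma}
\begin{proof}
Let $\alpha\in D_i\setminus R$, $\gamma\in D_j\setminus R$ and $\gamma<\alpha$. The row $e_\alpha a_i$ vanishes on $R\cap\alpha$, so $P^{a_i}_Re_\alpha\in\ell_1(R\setminus\alpha)$ by Lemma \ref{basic} (1). As $a_j(\tau,\gamma)=0$ for $\tau\in R\setminus\alpha$, we get $a(\alpha,\gamma)=0$. Thus $a\in\M(D)$.

It is enough to check (1) for $u=e_\alpha$. If $\alpha\in R$, then $P_Ru=u$. If $\alpha\in D_i\setminus R$, then the equality holds on $R$ by the definition of $P_R$ and on $D_j\setminus R$ by the definition of $a$. In (2) we have $P_Ru\in\ell_1(R\setminus\beta)$ by Lemma \ref{basic} (1), so $(P_Ru)a$ vanishes on $D\cap\beta$ and we can apply (1).
\end{proof}

The following lemma is the combinatorial core of the construction.

\begin{lemma}\label{amalgam}
In the situation of Definition \ref{def-amalgam} suppose that each $a_i$ is admissible, that $R$ is closed in each $D_i$, and that the sets $D_i$ are pairwise in $\Delta$-position. Then each $D_i$ is norming for $a$, and $a$ is admissible.
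\end{lemma}
\begin{proof}
If $\alpha\in D\setminus D_j$, say $\alpha\in D_i\setminus R$, then $P_{D_j}e_\alpha=P_Re_\alpha$ by Lemma \ref{vanishing} (1). This vector has norm smaller than $1/2$, because $R$ is closed in $D_i$ and $a_i$ is admissible. So $D_j$ is norming for $a$.

Now fix $F$ closed in $D$. The set $F_i=F\cap D_i$ is closed in $D_i$, and hence norming for $a_i$. If $F\subseteq D_i$ for some $i$, then $F$ is norming for $a$ by Lemma \ref{basic} (2). So assume that $F$ meets at least two of the sets $D_i\setminus R$. Let
$$\eta=\max(F\setminus R),$$
let $k$ be the index with $\eta\in D_k$, and let
$$\xi=\max(F\setminus D_k).$$
Then $\xi<\eta$, and neither of these ordinals is in $R$. By Definition \ref{def-delta} (a) we have $R\cap\xi\subseteq f(\{\xi,\eta\})$. Since $F$ is closed, this gives
\begin{equation}\label{root-inside}
R\cap(\xi+1)=R\cap\xi\subseteq F.
\end{equation}
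We have to show that $\|P_Fe_\alpha\|_1<1/2$ for each $\alpha\in D\setminus F$.

\smallskip
\noindent{\it Case 1.} $\alpha\in D_k\setminus F$.

Let $u=e_\alpha-P_{F_k}e_\alpha\in\ell_1(D_k)$. The function $ua$ vanishes on $F_k$, so by \eqref{root-inside} it vanishes on $R\cap(\xi+1)$. By Lemma \ref{vanishing} (2) it vanishes on $D_j\cap(\xi+1)$ for all $j\neq k$, and these sets cover $F\setminus D_k$. So $ua$ vanishes on $F$. This means that $P_Fe_\alpha=P_{F_k}e_\alpha$, and the latter vector has norm smaller than $1/2$.

Since $R\subseteq D_k$, it follows from this case that
\begin{equation}\label{contraction}
\|P_Fv\|_1\leq\|v\|_1\quad\hbox{for all } v\in\ell_1(F\cup R).
\end{equation}

\smallskip
\noindent{\it Case 2.} $\alpha\in D_i\setminus(F\cup R)$ for some $i\neq k$.

We claim that the set
$$G=F_i\cup(R\cap\eta)$$
is closed in $D_i$. Take distinct $\tau,\zeta\in G$. If both belong to $F_i$, then $f(\{\tau,\zeta\})\cap D_i\subseteq F_i$. So we may assume that $\tau\in R\cap\eta$. If $\zeta\in R$, then $f(\{\tau,\zeta\})\cap D_i\subseteq R\cap\tau\subseteq G$, as $R$ is closed in $D_i$. If $\zeta\notin R$, then $\zeta\in F_i\setminus R$. Applying Definition \ref{def-delta} (b) to $D_i$ and $D_k$, and using $\zeta,\eta\in F$, we get
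$$f(\{\tau,\zeta\})\cap D_i\subseteq f(\{\zeta,\eta\})\cap D_i\subseteq F_i.$$
This proves the claim.

As $\alpha\notin G$ and $a_i$ is admissible, the vector $v=P_Ge_\alpha$ has norm smaller than $1/2$. The function $(e_\alpha-v)a$ vanishes on $G$, which includes $F_i$ and $R\cap(\eta+1)$. By Lemma \ref{vanishing} (2) it vanishes on $D_j\cap(\eta+1)$ for all $j\neq i$, and these sets cover $F\setminus D_i$. So it vanishes on $F$, that is, $P_Fe_\alpha=P_Fv$. Since $G\subseteq F\cup R$, we conclude from \eqref{contraction} that $\|P_Fe_\alpha\|_1\leq\|v\|_1<1/2$.
\end{proof}

\begin{lemma}\label{thinning}
Let $(D_\xi)_{\xi<\omega_1}$ be a $\Delta$-system of finite subsets of $\omega_2$ with root $R$. There is an infinite $I\subseteq\omega_1$ such that $R$ is closed in $D_\xi$ for each $\xi\in I$ and the sets $D_\xi$ for $\xi\in I$ are pairwise in $\Delta$-position.
\end{lemma}
\begin{proof}
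The union of the values of $f$ on $[R]^2$ is countable, so it meets only countably many of the pairwise disjoint sets $D_\xi\setminus R$. After discarding these indices, $R$ is closed in each $D_\xi$. Equal sets are trivially in $\Delta$-position. So by the property $\Delta$ every uncountable set of indices contains $\xi\neq\eta$ with $D_\xi,D_\eta$ in $\Delta$-position. The Dushnik--Miller theorem $\omega_1\rightarrow(\omega_1,\omega)^2$ now provides $I$.
\end{proof}

\section{Consistency results}\label{consistency}

By a \emph{box} in $\M(D)$ we mean a product, indexed by $[D]^2$, of nonempty open intervals with rational endpoints. If $|D|\leq1$, the only box is the one-point space $\M(D)$.

\begin{definition}\label{def-P}
The partial order $\PP$ consists of the pairs $p=(D_p,U_p)$ such that
\begin{enumerate}[(a)]
\item $D_p$ is a finite subset of $\omega_2$,
\item $U_p$ is a box in $\M(D_p)$ all of whose elements are admissible.
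\end{enumerate}
We put $q\leq p$ if $D_q\supseteq D_p$ and for every $a\in U_q$
\begin{enumerate}[(i)]
\item $a|D_p\in U_p$,
\item $D_p$ is norming for $a$.
\end{enumerate}
\end{definition}

The relation $\leq$ is transitive by Lemma \ref{basic} (2). The cardinality of $\PP$ is $\omega_2$.

\begin{lemma}\label{extension}
Let $p_1,\dots,p_m\in\PP$ and let $D\subseteq\omega_2$ be a finite set including all $D_{p_i}$. Suppose that $a\in\M(D)$ is admissible and that for each $i$ the set $D_{p_i}$ is norming for $a$ and $a|D_{p_i}\in U_{p_i}$. Then for every neighbourhood $W$ of $a$ there is $q\leq p_1,\dots,p_m$ with $D_q=D$ and $U_q\subseteq W$.
\end{lemma}
\begin{proof}
By Lemma \ref{basic} (3) the hypotheses on $a$ define an open set. So any sufficiently small box around $a$ can serve as $U_q$.
\end{proof}

\begin{lemma}\label{density}
For every $\gamma<\omega_2$ and $\varepsilon>0$ the conditions $q$ such that $\gamma\in D_q$ and $U_q$ has diameter smaller than $\varepsilon$ form a dense subset of $\PP$.
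\end{lemma}
\begin{proof}
Let $p\in\PP$ and $b\in U_p$. If $\gamma\in D_p$, apply Lemma \ref{extension} to $b$. Otherwise let $D=D_p\cup\{\gamma\}$ and extend $b$ to $a\in\M(D)$ by putting $a(\alpha,\gamma)=a(\gamma,\alpha)=0$ for $\alpha\in D_p$. For any $F\subseteq D$ we have $P^a_Fe_\alpha=P^b_{F\cap D_p}e_\alpha$ for $\alpha\in D_p$, and $P^a_Fe_\gamma=0$ if $\gamma\notin F$. Hence $a$ is admissible and $D_p$ is norming for $a$. Apply Lemma \ref{extension} to $a$.
\end{proof}

\begin{lemma}\label{ccc}
$\PP$ is c.c.c.
\end{lemma}
\begin{proof}
Let $p_\xi\in\PP$ for $\xi<\omega_1$, and pick $a_\xi\in U_{p_\xi}$ with rational entries. Passing to an uncountable subfamily, we may assume that the sets $D_{p_\xi}$ form a $\Delta$-system with root $R$ and that $a_\xi|R$ does not depend on $\xi$. Take two distinct elements $\xi,\eta$ of the set $I$ from Lemma \ref{thinning}. By Lemma \ref{amalgam} the amalgam of $a_\xi$ and $a_\eta$ satisfies the hypotheses of Lemma \ref{extension} for $p_\xi$ and $p_\eta$. So these conditions are compatible.
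\end{proof}

\begin{lemma}\label{approximation}
Let $\beta<\omega_2$ and $\varepsilon>0$. Suppose that for each $\xi<\omega_2$ we are given $p_\xi\in\PP$ and $\gamma_\xi<\omega_2$ such that $\beta,\gamma_\xi\in D_{p_\xi}$, and that the ordinals $\gamma_\xi$ are distinct. Then there are $\xi_1,\dots,\xi_m<\omega_2$, rationals $c_1,\dots,c_m$ and $q\leq p_{\xi_1},\dots,p_{\xi_m}$ such that
\begin{equation}\label{close}
\Big|a(\alpha,\beta)-\sum_{i=1}^m c_i\,a(\alpha,\gamma_{\xi_i})\Big|<\varepsilon
\end{equation}
for all $a\in U_q$ and all $\alpha\in D_q$.
\end{lemma}
\begin{proof}
Pick $a_\xi\in U_{p_\xi}$ with rational entries, and a rational $\delta_\xi>0$ such that $U_{p_\xi}$ includes the closed ball of radius $\delta_\xi$ around $a_\xi$. We may assume that the sets $D_{p_\xi}$ form a $\Delta$-system. Its root $R$ contains $\beta$. At most $\omega_1$ of the pairwise disjoint sets $D_{p_\xi}\setminus R$ have an element below $\max R$. So, keeping $\omega_2$ many indices, we may also assume that
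\begin{itemize}
\item all elements of $D_{p_\xi}\setminus R$ are bigger than $\max R$, and $\gamma_\xi\notin R$;
\item $\delta_\xi=\delta$ and $a_\xi|R=r$ do not depend on $\xi$;
\item for each $\tau\in R$ the number $w(\tau)=a_\xi(\tau,\gamma_\xi)$ does not depend on $\xi$.
\end{itemize}
Fix an even $m\geq2$ with $1/(m\delta)<\varepsilon$. By Lemma \ref{thinning} there are distinct $\xi_1,\dots,\xi_m$ such that the sets $D_i=D_{p_{\xi_i}}$ are pairwise in $\Delta$-position and $R$ is closed in each of them. Let $b_i$ be obtained from $a_{\xi_i}$ by changing only the entries
$$b_i(\tau,\gamma_{\xi_i})=w(\tau)+(-1)^i\delta\, r(\tau,\beta)\quad\hbox{for }\tau\in R.$$
These entries lie above the diagonal, and by Lemma \ref{basic} (4) each of them has moved by at most $\delta$. Hence $b_i\in U_{p_{\xi_i}}$, and in particular $b_i$ is admissible. Also $b_i|R=r$. Let $a$ be the amalgam of $b_1,\dots,b_m$, and put $c_i=(-1)^i/(m\delta)$.

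We check \eqref{close} for this $a$. If $\alpha\in R$, then, as $m$ is even,
$$\sum_{i=1}^mc_i\,a(\alpha,\gamma_{\xi_i})=\frac{w(\alpha)}{m\delta}\sum_{i=1}^m(-1)^i+r(\alpha,\beta)=a(\alpha,\beta).$$
If $\alpha\in D_j\setminus R$, then $\alpha>\max R$, so the row $e_\alpha a$ vanishes on $R$. By Lemma \ref{vanishing} it vanishes on $D_i$ for all $i\neq j$. So the left-hand side of \eqref{close} equals $|c_j\,b_j(\alpha,\gamma_{\xi_j})|\leq1/(m\delta)<\varepsilon$.

Thus the matrices satisfying \eqref{close} for all $\alpha$ form a neighbourhood $W$ of $a$. By Lemma \ref{amalgam} we can apply Lemma \ref{extension} to $a$ and $W$, which gives $q$.
\end{proof}

\begin{theorem}\label{main-positive}
Suppose that there is a function with the property $\Delta$. Then there is a c.c.c. partial order of cardinality $\omega_2$ which forces that some Banach space $X$ of density $\omega_2$, with $X^*$ isometric to $\ell_1(\omega_2)$, admits an overcomplete set.
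\end{theorem}
\begin{proof}
Let $\GG\subseteq\PP$ be generic over the ground model $V$. By Lemma \ref{ccc} cardinals are preserved.

\smallskip
\noindent{\it The space.} Let $\alpha<\gamma<\omega_2$. Consider the factors with index $\{\alpha,\gamma\}$ of the boxes $U_p$, where $p\in\GG$ and $\alpha,\gamma\in D_p$. These intervals have the finite intersection property, and by Lemma \ref{density} they are arbitrarily short. So in $V[\GG]$ their closures have exactly one common point $A(\alpha,\gamma)$. Put $A(\alpha,\alpha)=1$ and $A(\gamma,\alpha)=0$. For each $q\in\GG$ the matrix $A|D_q$ is a limit of rational matrices from $U_q$. Therefore $|A(\alpha,\gamma)|\leq1$ for all $\alpha,\gamma$, and
\begin{equation}\label{half}
\|P^{A|D_q}_{D_p}e_\alpha\|_1\leq1/2\quad\hbox{if } p,q\in\GG,\ q\leq p\hbox{ and }\alpha\in D_q\setminus D_p.
\end{equation}
Define $x_\gamma\in\ell_\infty(\omega_2)$ by $x_\gamma(\alpha)=A(\alpha,\gamma)$. Let $X$ be the closed linear span of $\{x_\gamma:\gamma<\omega_2\}$, and let $E_p=\lin\{x_\gamma:\gamma\in D_p\}$ for $p\in\GG$. The spaces $E_p$ form a directed family whose union is dense in $X$. If $\beta<\gamma$, then $\|x_\gamma-x_\beta\|\geq|x_\gamma(\gamma)-x_\beta(\gamma)|=1$. So the vectors $x_\gamma$ are distinct and $\dens(X)=\omega_2$.

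Let $p\in\GG$ and $\alpha\in\omega_2\setminus D_p$. There is $q\leq p$ in $\GG$ with $\alpha\in D_q$. The vector $v\in\ell_1(D_p)$ appearing in \eqref{half} satisfies $x(\alpha)=\sum_{\tau\in D_p}v(\tau)x(\tau)$ for all $x\in E_p$. Consequently
\begin{equation}\label{norm}
\|x\|=\max_{\alpha\in D_p}|x(\alpha)|\quad\hbox{for all } p\in\GG\hbox{ and nonzero } x\in E_p.
\end{equation}

\smallskip
\noindent{\it The set $\{x_\gamma:\gamma<\omega_2\}$ is overcomplete.} We argue in $V$. Suppose that $p\in\PP$ forces that $\dot S$ is a subset of $\omega_2$ of cardinality $\omega_2$. Fix $\beta<\omega_2$ and a rational $\varepsilon>0$. For each $\xi<\omega_2$ there are $\gamma_\xi\geq\xi$ and $p_\xi\leq p$ such that $p_\xi\forces\check\gamma_\xi\in\dot S$. By Lemma \ref{density} we may assume that $\beta,\gamma_\xi\in D_{p_\xi}$, and after passing to a subfamily of cardinality $\omega_2$ we may assume that the ordinals $\gamma_\xi$ are distinct. Take $\xi_i$, $c_i$ and $q$ from Lemma \ref{approximation}. Then $q\leq p$, and $q$ forces that all $\gamma_{\xi_i}$ are in $\dot S$. By \eqref{close} and \eqref{norm} it also forces that
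$$\Big\|\dot x_\beta-\sum_{i=1}^mc_i\dot x_{\gamma_{\xi_i}}\Big\|\leq\varepsilon.$$
The same argument applies below any extension of $p$. Hence in $V[\GG]$, for every $S\subseteq\omega_2$ of cardinality $\omega_2$, the closed linear span of $\{x_\gamma:\gamma\in S\}$ contains all $x_\beta$ and so equals $X$.

\smallskip
\noindent{\it The dual space.} We return to $V[\GG]$. Define $J:\ell_1(\omega_2)\rightarrow X^*$ by $(Ju)(x)=\sum_\alpha u(\alpha)x(\alpha)$. Clearly $\|J\|\leq1$. By \eqref{norm} and the invertibility of $A|D_p$, restriction to $D_p$ is an isometry of $E_p$ onto $\ell_\infty(D_p)$. So $u\mapsto(Ju)|E_p$ is an isometry of $\ell_1(D_p)$ onto $E_p^*$. It follows that $J$ is an isometric embedding, and it remains to see that its range is dense.

Let $x^*\in X^*$ have norm one and let $\varepsilon>0$. For $p\in\GG$ let $u_p\in\ell_1(D_p)$ be such that $Ju_p=x^*$ on $E_p$. Then $\|u_p\|_1=\|x^*|E_p\|$, so we can fix $p\in\GG$ with $\|u_p\|_1>1-\varepsilon$. Let $q\leq p$ be in $\GG$ and write $u_q=v+w$, where $v\in\ell_1(D_p)$ and $w\in\ell_1(D_q\setminus D_p)$. With $P=P^{A|D_q}_{D_p}$ we have $u_p=Pu_q=v+Pw$, and $\|Pw\|_1\leq\|w\|_1/2$ by \eqref{half}. Thus
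$$1-\varepsilon<\|v\|_1+\|w\|_1/2\leq1-\|w\|_1/2,$$
so $\|w\|_1<2\varepsilon$. Therefore $\|(x^*-Ju_p)|E_q\|=\|u_q-u_p\|_1=\|w-Pw\|_1<3\varepsilon$. As $q$ was arbitrary, $\|x^*-Ju_p\|\leq3\varepsilon$.
\end{proof}

\begin{corollary}\label{any-c}
The existence of an isometric predual of $\ell_1(\omega_2)$ of density $\omega_2$ with an overcomplete set is consistent with $\cc=\omega_2$, and also with $\cc$ arbitrarily large.
\end{corollary}
\begin{proof}
In the constructible universe fix a cardinal $\lambda\geq\omega_2$ of uncountable cofinality and add $\lambda$ Cohen reals. In the extension $\cc=\lambda$, and $\square_{\omega_1}$ still holds because cardinals are preserved. So Theorems \ref{delta-exists} and \ref{main-positive} apply. A c.c.c. partial order of cardinality $\omega_2\leq\cc$ does not change the value of $\cc$.
\end{proof}

\section{Negative results}\label{negative}

We will use three standard facts (see \cite{juhasz}): a regular space of density at most $\lambda$ has weight at most $2^\lambda$; the weight of a compact space equals its net weight; and for an infinite compact $L$ the density of $C(L)$ equals the weight of $L$.

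\begin{theorem}\label{main-negative}
Suppose that a Banach space $X$ of density $\kappa$ admits an overcomplete set. Then $\kappa\leq2^\lambda$ for every infinite cardinal $\lambda$ such that $\lambda^+\neq\cf(\kappa)$. In particular:
\begin{enumerate}
\item if $\cf(\kappa)\neq\omega_1$, then $\kappa\leq\cc$;
\item if $\cf(\kappa)=\omega_1$, then $\kappa<2^{\omega_1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\kappa>2^\lambda$ and put $\theta=(2^\lambda)^+$. By Theorem \ref{known} (1) we have $\cf(\kappa)\leq\cc<\theta$. So $\kappa\neq\theta$, and hence $\kappa>\theta>\lambda^+$. By Lemmas \ref{chain} and \ref{sequence} there is no convergent $\lambda^+$-sequence in $B_{X^*}$. By Theorem \ref{tightness} the tightness of $B_{X^*}$ is at most $\lambda$.

Since $\dens(X)>\theta$, we can recursively choose $x_\xi^*\in B_{X^*}$ and $x_\xi\in X$ for $\xi<\theta$ such that $x_\xi^*(x_\xi)=1$ and $x_\xi^*(x_\eta)=0$ for $\eta<\xi$. Let $L$ be the closure of $\Gamma=\{x_\xi^*:\xi<\theta\}$ in $B_{X^*}$. Then $L$ is the union of the closures of the subsets of $\Gamma$ of cardinality at most $\lambda$. By the Hausdorff formula there are $\theta^\lambda=\theta$ such subsets, and the closure of each of them has weight at most $2^\lambda$. So $L$ has a network of cardinality at most $\theta$, and therefore $\dens(C(L))\leq\theta$.

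Define $T:X\rightarrow C(L)$ by $(Tx)(x^*)=x^*(x)$, and let $Z$ be the closure of $T[X]$. As $\|Tx_\xi-Tx_\eta\|\geq1$ for $\eta<\xi<\theta$, the density of $Z$ is exactly $\theta$. Since $\theta$ is regular and uncountable, the closed linear spans $Z_\xi$ of the initial segments of a dense $\theta$-sequence in $Z$ form a $\theta$-chain in $Z$. The subspaces $T^{-1}[Z_\xi]$ are proper because $T[X]$ is dense in $Z$, so they form a $\theta$-chain in $X$. Lemma \ref{chain} gives $\cf(\kappa)=\theta$, a contradiction.

For (1) take $\lambda=\omega$. For (2) take $\lambda=\omega_1$ and recall that $\cf(2^{\omega_1})>\omega_1$.
\end{proof}

\begin{corollary}\label{gch}
Assume either {\sf PFA}, or {\sf CH} together with $2^{\omega_1}<\omega_{\omega_1}$ {\rm(}for example {\sf GCH}{\rm)}. Then every Banach space which admits an overcomplete set has density at most $\omega_1$.
\end{corollary}
\begin{proof}
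Let $\kappa$ be the density. {\sf PFA} implies $\cc=2^{\omega_1}=\omega_2$, so $\kappa\leq\omega_2$ by Theorem \ref{main-negative}, and $\kappa\neq\omega_2$ by Theorem \ref{known} (2). Under the second hypothesis use Theorem \ref{main-negative} and the fact that $\omega_1$ is the only cardinal of cofinality $\omega_1$ below $\omega_{\omega_1}$.
\end{proof}

The space of Theorem \ref{main-positive} has the same dual as $C(K)$ for a scattered compact $K$ of cardinality $\omega_2$, but by \cite{over} such a $C(K)$ has no overcomplete set. The cofinality hypothesis of that result can be removed.

\begin{theorem}\label{scattered}
If $K$ is a scattered compact space and $|K|>\omega_1$, then $C(K)$ does not admit an overcomplete set.
\end{theorem}
\begin{proof}
The density of $C(K)$ is $\kappa=|K|$. Let $\mu=\omega_1$ if $\cf(\kappa)\neq\omega_1$, and $\mu=\omega_2$ otherwise. Then $\mu<\kappa$ and $\mu\neq\cf(\kappa)$. As $K$ embeds in $B_{C(K)^*}$, by Lemmas \ref{chain} and \ref{sequence} it is enough to find a convergent $\mu$-sequence in $K$.

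By compactness some point of $K$ has no neighbourhood of cardinality smaller than $\mu$. Let $t$ be such a point of the least Cantor--Bendixson rank, and let $U$ be a compact neighbourhood of $t$ in which all other points have smaller rank. For every open $W\ni t$ the compact set $U\setminus W$ is covered by finitely many sets of cardinality smaller than $\mu$. So any injective $\mu$-sequence in $U$ converges to $t$.
\end{proof}

\section{Independence results}\label{independence-section}

The implications in the next lemma are essentially those noted in \cite{hyperplanes}. We include the short proof.

\begin{lemma}\label{diagonal}
Suppose that a Banach space $X$ of density $\omega_2$ admits an overcomplete set. Then:
\begin{enumerate}
\item $X$ is not a union of $\omega_1$ hyperplanes;
\item for every $\Gamma\subseteq X^*$ of cardinality $\omega_1$ there is $x\in X$ such that the map $x^*\mapsto x^*(x)$ is injective on $\Gamma$;
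\item $B_{X^*}$ is a nonmetrizable compact space with a small diagonal.
\end{enumerate}
\end{lemma}
\begin{proof}
A hyperplane contains at most $\omega_1$ elements of the overcomplete set, so $\omega_1$ hyperplanes cannot cover this set. This proves (1). To get (2), apply (1) to the kernels of the differences of distinct elements of $\Gamma$.

The ball $B_{X^*}$ is nonmetrizable since $X$ is nonseparable. Let $\{(y_\xi^*,z_\xi^*):\xi<\omega_1\}$ be an uncountable subset of $B_{X^*}^2$ disjoint from the diagonal. By (2) there is $x\in X$ with $y_\xi^*(x)\neq z_\xi^*(x)$ for all $\xi<\omega_1$. So for some $\varepsilon>0$ uncountably many of these pairs belong to $\{(y^*,z^*):|y^*(x)-z^*(x)|\geq\varepsilon\}$, which is closed and disjoint from the diagonal.
\end{proof}

\begin{theorem}\label{independence}
Each of the following statements is independent of {\sf ZFC}.
\begin{enumerate}
\item Every Banach space which admits an overcomplete set has density at most $\omega_1$.
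\item Every nonseparable Banach space is a union of $\omega_1$ hyperplanes.
\item Every compact space with a small diagonal is metrizable.
\end{enumerate}
\end{theorem}
\begin{proof}
All three statements fail in the models of Corollary \ref{any-c}, by Lemma \ref{diagonal}. All three hold under {\sf GCH}: the first by Corollary \ref{gch}, the second by \cite[Theorem 3]{hyperplanes}, and the third by \cite{js}.
\end{proof}

The last corollary concerns the question on direct sums from Section 7 of \cite{over}.

\begin{corollary}\label{sums}
It is consistent that two Banach spaces admit overcomplete sets while their direct sum does not.
\end{corollary}
\begin{proof}
Let $X$ be the space of Theorem \ref{main-positive}. By \cite{over} the space $c_0(\omega_1)$ admits an overcomplete set. The sum $X\oplus c_0(\omega_1)$ has density $\omega_2$, and the subspaces $X\oplus c_0(\alpha)$ for $\alpha<\omega_1$ form an $\omega_1$-chain in it. Apply Lemma \ref{chain}.
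\end{proof}

\section{Final remarks and questions}

Our results do not give a complete list of the cardinals which can consistently be densities of spaces with overcomplete sets. The construction does not go beyond $\omega_2$, because Lemma \ref{amalgam} relies on a function with the property $\Delta$. The method of \cite{bs} has the same well-known limitation in the case of thin-tall scattered spaces (see \cite{brech}).

\begin{question}
Is it consistent that a Banach space of density bigger than $\omega_2$ admits an overcomplete set?
\end{question}

In particular, the question of \cite{over} on singular densities remains open, although by Corollary \ref{gch} there is no {\sf ZFC} example. We were also unable to obtain the bound $\cc$ in the second case of Theorem \ref{main-negative}.

\begin{question}
Can one prove in {\sf ZFC} that no Banach space of density $\kappa$ admits an overcomplete set when $\cf(\kappa)=\omega_1$ and $\cc<\kappa<2^{\omega_1}$?
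\end{question}

A positive answer would show that every overcomplete set has cardinality at most $\cc$, and would reduce the second hypothesis of Corollary \ref{gch} to {\sf CH} alone.

Finally, the compact space of Lemma \ref{diagonal} is convex, and linear combinations are used in an essential way in Lemma \ref{approximation}. This suggests the following.

\begin{question}
Is it consistent that a space of the form $C(K)$ and of density $\omega_2$ admits an overcomplete set? Can a nonmetrizable compact space with a small diagonal be zero-dimensional?
\end{question}

\end{document}
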